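\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BV}{\mathbb V}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\FX}{\mathfrak X}
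\newcommand{\bh}{\mathbf h}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fr}{Fr}

\title[Higher derivatives and special cycles]{Higher derivatives of weighted representation densities and special cycles with parahoric level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Cho's duality identity for the first derivatives of weighted representation densities to all orders, with coefficients in closed form. Over local fields of positive characteristic, we prove that the corrected $r$-th derivative is an intersection number of special cycles on unitary local shtukas with $r$ legs. This holds for every $r$, every rank, every parahoric level and every mixture of special cycles.
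\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section1}

The local Kudla--Rapoport conjecture \cite{KR}, proved by Li and Zhang \cite{LZ}, computes the intersection number of $n$ special divisors on a unitary Rapoport--Zink space with hyperspecial level as the derivative of a representation density. At minuscule (that is, maximal) parahoric level there are two kinds of special divisors, $\CZ$ and $\CY$, and the derivative needs correction terms. The main theorem of Cho \cite[Theorem 3.16]{Cho} is a duality identity between first derivatives of weighted representation densities. Cho conjectured that its constants are the correction terms, and proved this in rank $2$.

After the work of Cho, He and Zhang \cite{CHZ}, Luo \cite{Luo} reformulated and proved the conjecture for all maximal parahoric levels and all mixed cycles over $p$-adic fields with $p$ odd. For Iwahori level, Cho, He, Lee and Zhang \cite{CHLZ} have recently stated a conjecture and proved it in rank $2$. All of these formulas concern the first derivative. Over function fields, Feng, Yun and Zhang \cite{FYZ} interpret derivatives of every order by shtukas with several legs, but without level structure.

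The purpose of this paper is to treat derivatives of every order at every parahoric level. We begin with the level of \cite{Cho}, where the answer is completely explicit.

Let $F$ be a nonarchimedean local field with uniformizer $\pi$ and residue field $\BF_q$ of characteristic $p$. We allow $p=2$. Let $E/F$ be the unramified quadratic extension and let $\psi$ be an additive character of $F$ with conductor $O_F$. For $0\le i\le n$, put $\bA_i=\diag(1_{n-i},\pi^{-1}1_i)$. For $0\le t\le n$ and a nonsingular hermitian matrix $B$ of size $n$, the weighted representation density of \cite[Definition 3.1]{Cho} is the polynomial $W_{t,i}(B,X)$ such that
\[
W_{t,i}(B,q^{-2s})=\int_{\Herm_n}\int\psi\bigl(\Tr Y({}^t\bar Z\diag(\bA_i,1_{2s})Z-B)\bigr)\,dZ\,dY\qquad(s\ge0).
\]
Here $Z$ runs over the integral $(n+2s)\times n$ matrices whose first $n-t$ columns lie in the dual of $O_E^{n+2s}$ for the form $\diag(\bA_i,1_{2s})$. Both measures give volume $1$ to the integral matrices. For a block decomposition of $B$ with $B_{22}$ of size $t$, put
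\[
B^{\vee_t}=\begin{pmatrix}\pi B_{22}&B_{21}\\B_{12}&\pi^{-1}B_{11}\end{pmatrix}.
\]
For $0\le h\le n$, we put $d=\val\det B+h$ and define
\begin{equation}\label{eqD}
\cD_{t,h}(B,X)=\sum_{i=0}^h\frac{(-1)^h(1-X)\,q^{2in}(-q)^{(h-i)t}\,W_{t,i}(B,X)}{\prod_{0\le l\le h,\,l\ne i}\bigl((-q)^i-(-q)^l\bigr)\prod_{j=h}^n\bigl(1-(-q)^{i-j}X\bigr)}.
\end{equation}

\begin{theorem}\label{thmA}
For every $F$, the function $\cD_{t,h}(B,X)$ lies in $\BZ[X]$, and
\[
\cD_{t,h}(B,X)=X^{h-t}\,\cD_{n-t,n-h}(B^{\vee_t},X)=(-X)^d\,\cD_{t,h}(B,X^{-1}).
\]
\end{theorem}

For $n=2h$, the derivative at $X=1$ of the first equality is Cho's identity, and it gives product formulas for all of its constants (Appendix \ref{appendix}). Functional equations under $X\mapsto X^{-1}$ for the densities of vertex lattices are also obtained in the preprint \cite{FE}, which computes intertwining operators. We claim no priority for a symmetry of that kind.

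Our main result is the geometric meaning of the whole polynomial. Let $F=\BF_q((\pi))$. For $\eps\in\{\pm\}^r$ there is a moduli space $\CN^\eps$ of unitary local shtukas with $r$ legs and level $h$ (Section \ref{section2}). It has dimension $rn$, and the special cycles $\CZ(x)$ and $\CY(y)$ have codimension $r$. For $r=1$ it is the equal characteristic version of the space $\CN^h(1,n-1)$ of \cite{Cho}. Let $\CI^\eps_{t,h}(B)$ be the intersection number of
\[
\CZ(x_1),\dots,\CZ(x_{n-t}),\CY(y_1),\dots,\CY(y_t),
\]
where $x_1,\dots,x_{n-t},y_1,\dots,y_t$ have Gram matrix $B$.

\begin{theorem}\label{thmB}
Let $F=\BF_q((\pi))$. For all $r\ge0$ and $0\le h,t\le n$,
\[
\sum_{\eps\in\{\pm\}^r}\CI^\eps_{t,h}(B)=\Bigl(-2X\frac{d}{dX}\Bigr)^r\Bigl(X^{-d/2}\,\cD_{t,h}(B,X)\Bigr)\Big|_{X=1}.
\]
\end{theorem}

The case $r=1$ is Cho's conjectural formula in equal characteristic. The case $h=t=0$ is the local counterpart, at an inert place, of the formula of \cite{FYZ}. Both theorems are deduced from a result for arbitrary parahoric level, which we summarize as follows.

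\begin{theorem}[Theorem \ref{thmmain} and Proposition \ref{propregular}]
Let $F=\BF_q((\pi))$, fix any parahoric level, and take $n$ special cycles of arbitrary kinds attached to linearly independent vectors. There is a corrected weighted density $\CW$, which is a Laurent polynomial with integer coefficients, with the following properties.
\begin{enumerate}
\item Its correction factors are the unique solution of an explicit finite linear system, and they are regular at the central point.
\item For every $r$, its $r$-th central derivative is the sum over $\eps\in\{\pm\}^r$ of the intersection numbers on $\CN^\eps$.
\item Each individual intersection number is an explicit linear combination of the coefficients of $\CW$.
\end{enumerate}
\end{theorem}

The construction of $\CW$ and assertion (1) are valid over $p$-adic fields too. Our intersection formulas are proved only in equal characteristic. In particular, we do not prove the $p$-adic conjecture of \cite{CHLZ}.

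Following the method of Yun--Zhang \cite{YZ} and \cite{FYZ}, we write the intersection numbers as traces of correspondences on the fibres of a proper family. The comparison with densities in \cite{FYZ} uses small maps and Springer theory, and smallness fails at parahoric level. Instead, we regard both sides as functions on a space of hermitian representations of a cyclic quiver over a finite field. We show that their Fourier transforms are supported on the operators $\xi$ with $\xi^2=0$, and that they obey the same rule on passing to $\ker\xi/\im\xi$. By induction the difference of the two sides is constant, and it is then enough to evaluate it at one point. The use of Fourier transforms on quiver representations goes back to Lusztig \cite{Lus}, and our two correspondences are modelled on those in \cite[Chapter 4]{CG}. The idea of fixing correction terms on test lattices whose cycles are empty is taken from \cite{HSY} and \cite{CHZ}.

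Section \ref{section2} constructs the moduli spaces and the special cycles. Section \ref{section3} treats the densities and their Fourier transforms. In Section \ref{section4} we compute the Fourier transforms of the intersection numbers and prove the main theorem. Section \ref{section5} proves Theorems \ref{thmA} and \ref{thmB}, and Appendix \ref{appendix} compares them with \cite{Cho}.

\section{Unitary local shtukas and special cycles}\label{section2}

We first fix notation for an arbitrary $F$. Let $m\ge1$. For $a,b\in\BZ^{\BZ/m}$, put
\[
|a|=\sum a_i,\qquad a\cdot b=\sum a_ib_i,\qquad(\partial a)_i=a_{i+1}-a_i,\qquad\delta=(1,\dots,1).
\]
We call $a$ \emph{symmetric} if $a_i=a_{-i}$ for all $i$.

Let $\BV$ be a hermitian $E$-space of dimension $n$, with form $(\ ,\ )$ linear in the first variable. A \emph{chain} is a sequence of $O_E$-lattices $L=(L_i)_{i\in\BZ}$ with $L_i\subset L_{i+1}$ and $L_{i-m}=\pi L_i$. Its \emph{type} is the vector $\tau_i=\len(L_{i+1}/L_i)$. So the types are the vectors $\tau\ge0$ with $|\tau|=n$. Identifying $L_{i+m}$ with $L_i$ by $\pi$, we view a chain as a free $\BZ/m$-graded module over $O_E[u]/(u^m-\pi)$, where $u$ acts by the inclusions. Homomorphisms have degree $0$ unless stated otherwise.

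Write $\Lambda^*$ for the dual of a lattice $\Lambda$. The dual chain is $L_i^\vee=(L_{1-i})^*$. We call $L$ \emph{integral} if $L\subset L^\vee$, and then we put
\[
Q=L^\vee/L,\qquad v_i=\len Q_i.
\]
A self-dual chain has a symmetric type. Since terms may be repeated, every parahoric level is given by a symmetric type for some $m$. We fix a symmetric type $\bh$.

\subsection{The moduli space $\CN_{\bh}^\eps$}

In the rest of this section $F=\BF_q((\pi))$, and $k$ is an algebraic closure of $\BF_{q^2}$. For a $k$-algebra $R$, put $\BV_R=\BV\otimes_ER((\pi))$. Let $\sigma$ be the $q$-th power map on $R$, extended by $\sigma(\pi)=\pi$, and put $\{x\otimes a,y\otimes b\}=a\sigma(b)(x,y)$.

A chain $A$ of type $\bh$ over $R$ is a chain of finite projective $R[[\pi]]$-lattices in $\BV_R$ such that $A_{i+1}/A_i$ is locally free of rank $\bh_i$ over $R$. Locally it is a free graded $R[[u]]$-module. We put
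\[
A^\sharp_i=\{y\in\BV_R\mid\{y,A_{1-i}\}\subset R[[\pi]]\}.
\]
This is again a chain of type $\bh$, and it is dual to $\sigma^*A$.

An inclusion $A'\subset A$ is \emph{elementary} if every $A_i/A'_i$ is an invertible $R$-module. Then $\pi$ acts on $A/A'$ by a nilpotent scalar, called the \emph{leg}.

\begin{definition}
For $\eps\in\{\pm\}^r$, let $\CN^\eps_{\bh}(R)$ be the set of sequences $(A^0,\dots,A^r)$ of chains of type $\bh$ over $R$ such that $A^r=(A^0)^\sharp$ and, for $1\le j\le r$, there is an elementary inclusion $A^{j-1}\subset A^j$ if $\eps_j=+$, and $A^j\subset A^{j-1}$ if $\eps_j=-$. We denote its quotient by $\CT^j$ and its leg by $t_j$.
\end{definition}

For a free graded $k[u]$-module $N$ of rank $n$, let $\CH(N)$ be the variety of graded quotients $N\to\CT$ in which every $\CT_i$ is a line bundle. It is open in a vector bundle of rank $n$ over the stack $[\mathbb A^m/\mathbb G_m^m]$ of such modules $\CT$. Hence it is smooth of dimension $n$, and each map $u:\CT_i\to\CT_{i+1}$ vanishes on a smooth, possibly empty, divisor. The complement of these divisors is $\BP^{n-1}\times\mathbb G_m$, where the last coordinate is the leg.

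Let $N^j$ be $A^j$ if $\eps_j=+$, and the linear dual of $A^j$ if $\eps_j=-$. In both cases $A^{j-1}$ is determined by a point of $\CH(N^j)$.

\begin{lemma}\label{lemlocal}
\begin{enumerate}
\item The completion of $\CN^\eps_{\bh}$ along a closed subscheme of finite type is a noetherian formal scheme, formally smooth over $k$ of dimension $rn$.
\item The tangent bundle has a filtration with quotients $\Hom(A^{j-1},\CT^j)$ for $\eps_j=+$, and $\Hom(\CT^j,\BV_R/A^{j-1})$ for $\eps_j=-$.
\item Let $R_0$ be the complete local ring at a $k$-point. Choose a homogeneous basis of $A^0$ over $R_0$, and trivialize $A^r$ by the dual of its $\sigma$-pullback. Then there are subrings $k=R_r\subset\dots\subset R_0$ such that the modules $A^r,\dots,A^j$ and the maps between them are defined over $R_j$, and $R_{j-1}$ is a complete local ring of $\CH(N^j)$ over $R_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
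If $J\subset R$ is an ideal with $J^2=0$, then $\sigma$ factors through $R/J$. So a point over $R/J$ determines a lift of $A^r$ to $R$. The lifts of the point correspond to successive lifts of the points of the smooth varieties $\CH(N^r),\dots,\CH(N^1)$. This gives formal smoothness and (2).

It also shows that bounds modulo $J$ for the position of $A^0$ and for the nilpotence orders of the legs give bounds for all $A^j$ over $R$. Thus every infinitesimal neighbourhood of a closed subscheme of finite type is again of finite type, and (1) follows.

The trivialization in (3) defines a map from $\operatorname{Spf}R_0$ to the completion of the tower of varieties $\CH(N^j)$. It is bijective on tangent spaces by the above description. Both sides are formally smooth, so it is an isomorphism.
\end{proof}

\subsection{Special cycles}

\begin{definition}
For $i\in\BZ$ and $0\ne x\in\BV$, let $\CZ_i(x)\subset\CN^\eps_{\bh}$ be the closed locus where
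\begin{equation}\label{eqcycle}
x\in A^j_i\quad\text{and}\quad\{A^j_{1-i},x\}\subset R[[\pi]]
\end{equation}
for all $0\le j\le r$. The level $h$ of Section \ref{section1} is the case $m=2$, $\bh=(h,n-h)$, with $\CZ=\CZ_0$ and $\CY=\CZ_1$.
\end{definition}

\begin{proposition}\label{propregimm}
The cycle $\CZ_i(x)$ is locally defined by a regular sequence of length $r$, or is empty.
\end{proposition}

\begin{proof}
Condition \eqref{eqcycle} says that $x$ is a section of $A^j$ and that $\{\cdot,x\}$ is a section of its dual. We call these the two sections at $j$, and we write $s^j$ for the one in $N^j$.

Let $I$ be the ideal of $\CZ_i(x)$. With bases as in Lemma \ref{lemlocal}(3), the coordinates of the two sections at $r$ are obtained from those at $0$ by interchanging the sections and applying $\sigma$. So \eqref{eqcycle} holds for $j=r$ modulo $I^2$. Where it holds for $j$, it holds for $j-1$ exactly when $s^j$ vanishes in the quotient of $N^j$ which defines $A^{j-1}$. This is the vanishing of a section of a line bundle $\ell_j$. Hence $I/I^2$ has a filtration whose graded pieces are quotients of $\ell_r^{-1},\dots,\ell_1^{-1}$, and $I$ is locally generated by $r$ elements.

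It remains to show that $\dim R\le r(n-1)$ for every quotient domain $R$ of $R_0/I$. Let $K$ be its fraction field. The space of derivations of $K$ has dimension $\dim R$. Let $D_j$ be the subspace of derivations which kill the image of $R_j$. Then $D_r$ is the whole space, $D_0=0$, and $D_j/D_{j-1}$ embeds in the $n$-dimensional tangent space of $\CH(N^j)$ at our $K$-point. We show that this embedding is never surjective.

If $t_j=0$ in $K$, the image is tangent to one of the smooth divisors above. So assume $t_j\ne0$. Write the $K$-point as $([z_1:\dots:z_n],t_j)$, and write $s^j=(s_1(\pi),\dots,s_n(\pi))$ in a basis defined over $R_j$. The coefficients of the $s_l$ are killed by $D_j$, because the sections at $r$ have coefficients in $R^q$ and the maps between $A^r,\dots,A^j$ are defined over $R_j$. We have $\sum z_ls_l(t_j)=0$. If $s^j(t_j)\ne0$, differentiating this equation gives a nontrivial linear relation on the image.

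Suppose finally that $s^j(t_j)=0$. We claim that $t_j$ equals one of $t_{j+1},\dots,t_r$ or is a $q$-th power in $K$. In both cases $D_j$ kills $t_j$, which is again a nontrivial relation.

Assume the claim is false. Each modification is an isomorphism away from its leg, so one of the sections at $r$ vanishes at $\pi=t_j$. Then one of the sections at $0$ vanishes at $t_j^{1/q}$. This element is not in $K$, so it is not a leg, and a section at $r$ vanishes there too. Repeating the argument, one of the sections at $0$ vanishes at infinitely many of the distinct elements $t_j^{1/q^e}$. Since $x\ne0$, this section is nonzero modulo the maximal ideal of $R$. This contradicts the Weierstrass preparation theorem.
\end{proof}

The proof also shows that the normal bundle of $\CZ_i(x)$ has a filtration with quotients $\ell_1,\dots,\ell_r$.

\subsection{Intersection numbers of special cycles}\label{section2.3}

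Let $x_1,\dots,x_n$ be a basis of $\BV$ and let $i_1,\dots,i_n\in\BZ$. They generate the chain
\[
L_j=\bigoplus_l\pi^{\lceil(i_l-j)/m\rceil}O_Ex_l,
\]
and every chain arises in this way. The intersection $\CZ^\eps(L)=\bigcap_l\CZ_{i_l}(x_l)$ is the locus where $L_R\subset A^j\subset L^\vee_R$ for all $j$. It is empty unless $L$ is integral. In that case the subbundles $U^j=A^j/L_R$ of $Q\otimes_{\BF_{q^2}}R$ identify it with a closed subscheme of a product of Grassmannians. So we can define
\[
\CI^\eps_{\bh}(L)=\chi\bigl(O_{\CZ_{i_1}(x_1)}\otimes^{\BL}\dots\otimes^{\BL}O_{\CZ_{i_n}(x_n)}\bigr).
\]
By Proposition \ref{propXi} below, this number depends on the $x_l$ and $i_l$ only through $L$.

For a projective scheme $Z$, let $c_F(Z)=c(T_{\BP})\cap s(Z,\BP)$ be Fulton's canonical class. It does not depend on the embedding of $Z$ in a smooth variety $\BP$ \cite[Example 4.2.6]{Ful}. The next lemma is a case of Siebert's formula \cite{Sie}.

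\begin{lemma}\label{lemFulton}
Let $\FX$ be a noetherian formal scheme, formally smooth over $k$ and of pure dimension. Let $Z_1,\dots,Z_s$ be regularly embedded closed formal subschemes with normal bundles $N_l$, whose codimensions add up to $\dim\FX$. If $Z=\bigcap Z_l$ is a projective scheme, then
\[
\chi(O_{Z_1}\otimes^{\BL}\dots\otimes^{\BL}O_{Z_s})=\int_Zc\Bigl(\sum N_l-T_{\FX}\Bigr)\cap c_F(Z).
\]
If $\FX$ is a variety, this is also the degree of the intersection product.
\end{lemma}

\begin{proof}
Regard $Z$ as the intersection of $\prod Z_l$ with the diagonal of $\FX^s$, and deform to the normal cone. The Tor sheaves of the deformation are coherent on $Z\times\mathbb A^1$, so the Euler characteristic is constant. It is therefore that of the derived intersection of the cone $C_Z\FX\subset\bigoplus N_l|_Z$ with the zero section. By Riemann--Roch and \cite[Proposition 6.1]{Ful}, it equals $\int c(\sum N_l)\cap s(C_Z\FX)$. The cone $C_Z(\FX\times\BP)$ is an extension of $C_Z\FX$ by $T_\BP$, and also of $C_Z\BP$ by $T_\FX$. As in \cite[Example 4.2.6]{Ful}, this gives $c(T_\FX)\cap s(C_Z\FX)=c_F(Z)$.
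\end{proof}

For graded vector bundles $N$ and $N'$, define the $K$-theory class
\[
\langle N,N'\rangle=\sum_i[\Hom(N_i,N'_i)]-\sum_i[\Hom(N_i,N'_{i+1})].
\]

\begin{proposition}\label{propXi}
We have $\CI^\eps_{\bh}(L)=\int c(-\Xi)\cap c_F(\CZ^\eps(L))$, where
\[
\Xi=\sum_{\eps_j=+}\langle U^{j-1},\CT^j\rangle+\sum_{\eps_j=-}\langle\CT^j,Q/U^{j-1}\rangle.
\]
\end{proposition}

\begin{proof}
We apply Lemma \ref{lemFulton} and compute $T_\FX-\sum N_l$ from the filtrations above. If $\eps_j=+$, the sum of the line bundles $\ell_j$ of the $n$ cycles is $\Hom(L_R,\CT^j)$. So the $j$-th contribution is the class of the complex
\[
\Hom(A^{j-1},\CT^j)\to\Hom(L_R,\CT^j).
\]
This complex computes $R\Hom(U^{j-1},\CT^j)$ in graded $R[u]$-modules. By the standard resolution of a quiver representation, its class is $\langle U^{j-1},\CT^j\rangle$.

If $\eps_j=-$, we obtain dually the complex $\Hom(\CT^j,\BV_R/A^{j-1})\to\Hom(\CT^j,\BV_R/L_R^\vee)$, which computes $R\Hom(\CT^j,Q/U^{j-1})$.
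\end{proof}

\section{Weighted representation densities}\label{section3}

In this section $F$ is arbitrary, and $\dagger$ denotes adjoints. Let $N$ be a finite $O_E$-module with a hermitian form $H$ valued in $E/O_E$, and let $N_0$ be its radical. Diagonalizing $N/N_0$ gives the Gauss sum
\begin{equation}\label{eqGauss}
\sum_{c\in N}\psi(H(c,c))=(-q)^{\len N+\len N_0}.
\end{equation}
We also use the following duality, which is checked on chains of rank one. For chains $A$ and $A'$, the lattice $\Hom(A,A')$ is dual under the trace to $\Hom(A'^+,A)$, where $A'^+_j=\pi A'_{j+1}$.

\subsection{The densities of a chain}

Let $L$ be an integral chain of type $\tau$. Put $P=(L^\vee)^+$, so that $P_j=(L_{m-j})^*$. Let $\Herm(\BV)$ be the space of self-adjoint endomorphisms of $\BV$, and put $\Lambda=\Herm(\BV)\cap\Hom(P,L)$. The trace is integral on $\Hom(P,L^\vee)$, and hence on $\Lambda$. For $Y\in\Herm(\BV)/\Lambda$, put
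\[
L^Y=L+YP,\qquad w(Y)_j=\len(L_j^Y/L_j).
\]
The vector $w(Y)$ is symmetric, and $L^Y$ is a chain of type $\tau+\partial w(Y)$.

\begin{definition}
For a symmetric vector $w$, we put
\[
S_w(L)=\sum_{Y\in\Herm(\BV)/\Lambda,\ w(Y)=w}\psi(\Tr Y).
\]
\end{definition}

The index set is finite and stable under $O_F^\times$, so $S_w(L)\in\BZ$. Also $S_0(L)=1$. From now on, sums over $w$ run over symmetric vectors $w\ge0$.

Take a basis as in Section \ref{section2.3}, and let $B$ be the matrix of the form. The self-adjoint endomorphisms are the products $YB$ with $Y$ a hermitian matrix. In terms of this matrix $Y$, neither $\Lambda$ nor $w(Y)$ depends on $B$, and $w(Y)$ is invariant under $\Aut(L)$. We can therefore average $\psi(\Tr YB)$ over the $\Aut(L)$-orbit of $B$, which is compact and open. This shows that only a bounded set of $Y$ contributes. Hence $S_w(L)=0$ for almost all $w$.

Let $M$ be a self-dual chain, of any rank, with type $\bh'$. Give $\Hom(L,M)$ volume $1$. The weighted representation density is
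\[
\alpha(M,L)=\sum_{Y\in\Herm(\BV)/\Lambda}\int_{\Hom(L,M)}\psi\bigl(\Tr(\phi^\dagger\phi-1)Y\bigr)\,d\phi.
\]
By trace duality, the radical of the form $\Tr(\phi'^\dagger\phi Y)\bmod O_E$ on $\Hom(L,M)$ is $\Hom(L^Y,M)$. Splitting the module $M$ into chains of rank one, we see that this radical has colength $\bh'\cdot w(Y)$. So \eqref{eqGauss} gives
\begin{equation}\label{eqalpha}
\alpha(M,L)=\sum_wS_w(L)(-q)^{-\bh'\cdot w}.
\end{equation}
For $m=2$ this is the expansion used in \cite[Section 3.1]{Cho}.

\subsection{Hermitian torsion modules}

Here a module is a finitely generated graded $O_E[u]/(u^m-\pi)$-module. A \emph{form of weight $0$} (resp. \emph{$1$}) on a module $N$ is a hermitian form valued in $E/O_E$ for which $u$ is self-adjoint, and for which $N_i\perp N_j$ unless $i+j=0$ (resp. $i+j=1$).

For example, $Q$ has a nondegenerate form of weight $1$. The pairings $(Yp,p')$ on $P_j\times P_{m-j}$ identify $\Herm(\BV)/\Lambda$ with the group of forms of weight $0$ on $P$, as one sees in a homogeneous basis. The radical of $Y$ is the chain $P_Y$ attached to $L^Y$ in the same way as $P$ is attached to $L$. The quotient $P/P_Y$ has length vector $w(Y)$.

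In the following sums, $W$ runs over the isometry classes of modules with length vector $w$ and a nondegenerate form of weight $0$, and $\Aut W$ is the isometry group:
\begin{align*}
\Phi_w(Q)&=\sum_W\frac{(-q)^{\len\Hom(W,Q)}}{|\Aut W|},\\
\mu_w(P,Y)&=\sum_W\frac{|\{c\in\Hom(P,W)\mid c\text{ pulls the form back to }Y\}|}{|\Aut W|}.
\end{align*}
The number $\mu_w(P,0)$ depends only on the type $\tau$ of $L$, and we denote it by $\mu_w(\tau)$.

\begin{lemma}\label{lemmu}
We have $\mu_w(P,Y)=\mu_{w-w(Y)}(P_Y,0)=\mu_{w-w(Y)}(\tau+\partial w(Y))$.
\end{lemma}

\begin{proof}
Let $P'$ be a free module with $s$ generators in each degree. Let $n_w(P,Y)$ be the number of forms $Y^+$ of weight $0$ on $P\oplus P'$ which extend $Y$ and whose nondegenerate quotient has length vector $w(Y^+)=w$. Such forms correspond to isomorphism classes of surjections $(c,c'):P\oplus P'\to W$, with $c$ as in the definition of $\mu_w(P,Y)$. There are $q^{2s|w|}$ maps $c'$, and the proportion of surjective ones tends to $1$. Hence
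\[
\mu_w(P,Y)=\lim_{s\to\infty}q^{-2s|w|}n_w(P,Y).
\]

A form $Y^+$ consists of $Y$, a pairing $Z$ on $P'\times P$, and a form $Y'$ on $P'$. Let $Z_0$ be the restriction of $Z$ to $P'\times P_Y$, and let $P''\subset P'$ be the kernel of $Z_0$. There is a unique homomorphism $\lambda:P''\to P/P_Y$ with $Z(p',\cdot)=Y(\lambda p',\cdot)$.

In the nondegenerate quotient $W$ of $Y^+$, the image $I$ of $P_Y$ is isotropic. The module $W/I^\perp\cong P'/P''$ is dual to $I$. Also $I^\perp/I$ is the orthogonal sum of $P/P_Y$ and the nondegenerate quotient of the form $Y'|_{P''}-\lambda^*Y$. Therefore $w(Y^+)-w(Y)$ is determined by $Z_0$ and $Y'|_{P''}-\lambda^*Y$. The rule is the same as for the pair $(P_Y,0)$, for which $\lambda=0$.

Since $P''$ has finite index in $P'$, restriction of forms from $P'$ to $P''$ is surjective with finite kernel. So the translation by $\lambda^*Y$ does not change the number of possible $Y'$. Each $Z_0$ extends to exactly $q^{2s|w(Y)|}$ pairings $Z$. Thus
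\[
n_w(P,Y)=q^{2s|w(Y)|}\,n_{w-w(Y)}(P_Y,0),
\]
and we pass to the limit.
\end{proof}

\begin{proposition}\label{propPhi}
For an integral chain $L$ of type $\tau$, we have
\[
(-q)^{\tau\cdot w}\,\Phi_w(Q)=\sum_{w'}S_{w'}(L)\,\mu_{w-w'}(\tau+\partial w').
\]
\end{proposition}

\begin{proof}
Fix $W$. Taking adjoints is a semilinear bijection from $\Hom(P,W)$ to $\Hom(W,\BV/L)$, and these modules have length $\tau\cdot w$. The pullback of the form by $c$ is $Y=c^\dagger c$.

Consider the hermitian form $\Tr(c'^\dagger c)$ on $\Hom(P,W)$. The trace pairs $\Hom(P,W)$ perfectly with $\Hom(W,\BV/L^\vee)$, as one checks in rank one. So $c'$ lies in the radical if and only if $c'^\dagger(W)\subset Q$. By \eqref{eqGauss},
\[
\sum_c\psi(\Tr c^\dagger c)=(-q)^{\tau\cdot w+\len\Hom(W,Q)}.
\]
Divide by $|\Aut W|$ and sum over $W$. The left side becomes $\sum_Y\psi(\Tr Y)\mu_w(P,Y)$, and Lemma \ref{lemmu} applies.
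\end{proof}

A finite module is a direct sum of cyclic modules. We call the list of their lengths and of the degrees of their generators its \emph{shape}.

\begin{lemma}\label{lemshape}
There is a module $Q'$ for the field $\BF_q((\pi))$ which has the same shape as $Q$ and carries a nondegenerate form of weight $1$. It satisfies $\Phi_w(Q')=\Phi_w(Q)$ for all $w$.
\end{lemma}

\begin{proof}
Decompose all modules into cyclic ones. Homomorphisms and forms are then matrices. Their entries range over cyclic $O_E$-modules, or cyclic $O_F$-modules for the diagonal entries of forms, whose lengths depend only on the shapes. Invertibility and nondegeneracy are conditions on the leading coefficients of the entries, which lie in $\BF_{q^2}$. So the numbers of homomorphisms, of automorphisms and of nondegenerate forms depend only on $q$ and the shapes. This gives the existence of $Q'$.

By the orbit formula, $\Phi_w(Q)$ is the sum over shapes of $(-q)^{\len\Hom(W,Q)}$, multiplied by the number of nondegenerate forms on $W$ and divided by the number of module automorphisms of $W$. This gives the equality.
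\end{proof}

\subsection{Fourier transforms over the residue field}

A \emph{space of weight $0$} (resp. \emph{$1$}) is a $\BZ/m$-graded $\BF_{q^2}$-vector space with a nondegenerate hermitian form which pairs degree $i$ with degree $-i$ (resp. $1-i$). It is determined up to isometry by its dimension vector. For such a space $V$, with dimension vector $v$, let $\CR(V)$ and $\CR'(V)$ be the $\BF_q$-spaces of self-adjoint endomorphisms of degrees $1$ and $-1$. They have dimension $\sum v_iv_{i+1}$ and are dual under the trace.

For $F=\BF_q((\pi))$, the coefficient of $\pi^{-1}$ identifies modules with a nondegenerate form with pairs $(V,f)$, where $f\in\CR(V)$ is nilpotent.

A \emph{triple} $(V,f,\theta)$ consists of a space $V$ of weight $1$, an arbitrary $f\in\CR(V)$, and a vector $\theta$ such that $|\theta|=0$ and the vector
\[
\omega_i=v_{i+1}-\theta_i
\]
is symmetric. An integral chain $L$ of type $\tau$ gives a triple $(Q',u,\bh-\tau)$, because $(\partial v)_i=\tau_{-i}-\tau_i$. In equal characteristic we take $Q'=Q$.

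Suppose that $\xi\in\CR'(V)$ and $\xi^2=0$. Then $H=\ker\xi/\im\xi$ is a space of weight $1$, and $\rho_i=\dim\xi(V_{i+1})$ is symmetric. We have $\dim H_i=v_i-\rho_i-\rho_{i-1}$. Replacing $(V,\theta)$ by $(H,\theta-\partial\rho)$ replaces $\omega$ by $\omega-2\rho$.

Let $V^\circ=\BF_{q^2}[u]/(u^m-1)$, with $(u^i,u^j)=1$ if $i+j\equiv1\pmod m$ and $0$ otherwise. Let $f^\circ$ be multiplication by $u$ on $V^\circ$. Fix a nontrivial character $\psi_0$ of $\BF_q$.

\begin{definition}\label{defadm}
Let $\varphi$ be a function on isomorphism classes of triples, with values in a module over a polynomial ring $\BC[\Delta]$. Put
\[
\widehat\varphi(V,\xi,\theta)=\frac1{|\CR(V)|}\sum_{f\in\CR(V)}\psi_0(\Tr f\xi)\,\varphi(V,f,\theta).
\]
We call $\varphi$ \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(a)] If $\xi^2\ne0$, then $\widehat\varphi(V,\xi,\theta)=0$. If $\xi^2=0$, then
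\[
\widehat\varphi(V,\xi,\theta)=(-q)^{-\omega\cdot\rho}q^{\rho\cdot\rho}\,\widehat\varphi(H,0,\theta-\partial\rho).
\]
\item[(b)] $\varphi(V\perp V^\circ,0\oplus f^\circ,\theta)=\Delta\,\varphi(V,0,\theta)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemunique}
An admissible function which vanishes on all triples $(V,0,\theta)$ with $\min_iv_i=0$ is zero.
\end{lemma}

\begin{proof}
We use induction on $|v|$. By (a) and the induction hypothesis, $\widehat\varphi(V,\xi,\theta)=0$ for all $\xi\ne0$. So $\varphi(V,f,\theta)$ does not depend on $f$. If $\min v_i=0$, we take $f=0$. Otherwise $V\cong V'\perp V^\circ$, and we use (b) and the induction hypothesis.
\end{proof}

We now extend $\Phi_w$ to operators which need not be nilpotent. Let $W$ be the space of weight $0$ with dimension vector $w$, let $U(W)$ be its group of graded isometries, and put
\[
\widetilde\Phi_w(V,f)=\frac1{|U(W)|}\sum_{g\in\CR(W)}(-q)^{\dim\Hom((W,g),(V,f))}.
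\]
Let $T$ be a variable, and put
\[
X=T^{2m},\qquad\Delta=T^{-m}-T^m.
\]
For any function $\kappa:\{\theta\mid|\theta|=0\}\to\BQ[[T]]$, we define
\[
J_\kappa(V,f,\theta)=\sum_w\kappa(\theta-\partial w)\,T^{2|w|-|v|}(-q)^{\theta\cdot w}q^{-w\cdot\partial w}\,\widetilde\Phi_w(V,f)\in\BQ((T)).
\]

\begin{proposition}\label{propJ}
The function $J_\kappa$ is admissible. Moreover, there is a series $e_0(X)\in\BQ[[X]]$, independent of the triple, such that for nilpotent $f$
\begin{equation}\label{eqJnil}
J_\kappa(V,f,\theta)=e_0(X)\sum_w\kappa(\theta-\partial w)\,T^{2|w|-|v|}(-q)^{\theta\cdot w}q^{-w\cdot\partial w}\,\Phi_w(V,f).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Property (a).} On the graded linear maps $c:W\to V$, the hermitian form $\Tr(c'^\dagger(cg-fc))$ has radical $\Hom((W,g),(V,f))$. The Gauss sum gives
\[
\widetilde\Phi_w(V,f)=\frac{(-q)^{-v\cdot w}}{|U(W)|}\sum_{g,c}\psi_0\bigl(\Tr(c^\dagger cg)-\Tr(fcc^\dagger)\bigr).
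\]
The sum over $g$ forces $c^\dagger c=0$ and contributes $q^{\sum w_iw_{i+1}}$. The Fourier transform in $f$ forces $cc^\dagger=\xi$. Since $(\theta-v)\cdot w=-\omega\cdot w$, we obtain
\[
\widehat J_\kappa(V,\xi,\theta)=\sum_w\kappa(\theta-\partial w)\,T^{2|w|-|v|}(-q)^{-\omega\cdot w}q^{w\cdot w}\,\nu_w(V,\xi),
\]
where
\[
\nu_w(V,\xi)=\frac{|\{c\mid c^\dagger c=0,\ cc^\dagger=\xi\}|}{|U(W)|}.
\]
This vanishes unless $\xi^2=0$.

Assume $\xi^2=0$. The image $I$ of such a $c$ is a graded isotropic subspace containing $\im\xi$. For a given $I$, the possible maps $c^\dagger$ are the injective isometries of degree $-1$ from $V/I^\perp$, with the form $(\xi\,\cdot,\cdot)$, into $W$. The radical of this form is $\ker\xi/I^\perp=H/\bar I^\perp$, where $\bar I=I/\im\xi$. By Witt's theorem, a graded complement of the radical has $|U(W)|/|U(W')|$ isometric embeddings, where $W'$ is the space with dimension vector $w-\rho$. It remains to embed $H/\bar I^\perp$ in $W'$ with isotropic image. Summing over $\bar I$, we find
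\[
\nu_w(V,\xi)=\nu_{w-\rho}(H,0).
\]
Property (a) now follows from the identity
\[
(-q)^{-\omega\cdot w}q^{w\cdot w}=(-q)^{-\omega\cdot\rho}q^{\rho\cdot\rho}\cdot(-q)^{-(\omega-2\rho)\cdot(w-\rho)}q^{(w-\rho)\cdot(w-\rho)}.
\]

\emph{Property (b) and \eqref{eqJnil}.} Every $(W,g)$ is canonically the orthogonal sum of a nilpotent part and an invertible part. The invertible part has dimension vector $l\delta$ for some $l$, and it is equivalent to its degree $0$ piece with the self-adjoint automorphism $g^m$. Replacing $w$ by $w+l\delta$ multiplies the coefficient of $\widetilde\Phi_w$ in $J_\kappa$ by $X^l$. This proves \eqref{eqJnil} with
\[
e_0(X)=\sum_l\frac{X^l}{|U_l|}\sum_g1,
\]
where $U_l$ is the finite unitary group and $g$ runs over the invertible hermitian matrices of size $l$ over $\BF_{q^2}$.

Adding $(V^\circ,f^\circ)$ to $(V,0)$ replaces $e_0(X)$ by $T^{-m}e_1(X)$, where $e_1$ is the same series with the summand $1$ replaced by $(-q)^{\dim\ker(g-1)}$. We must show that $e_1/e_0=1-X$. Splitting off the generalized eigenspace for $1$, we see that this ratio involves only unipotent $g$. So it is unchanged if we let $g$ run over all hermitian matrices and replace $g-1$ by $g$. The denominator then becomes Euler's series
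\[
\mathrm E(X)=\sum_l\frac{q^{l^2}X^l}{|U_l|}=\sum_l\frac{X^l}{\prod_{i=1}^l(1-(-q)^{-i})}.
\]
By the Gauss sum,
\[
\sum_g(-q)^{\dim\ker g}=(-q)^{-l}\sum_{g}\sum_{c\in\BF_{q^2}^l}\psi_0((gc,c))=(-q)^{-l}q^{l^2}.
\]
So the numerator becomes $\mathrm E(-X/q)=(1-X)\mathrm E(X)$.
\end{proof}

\section{Intersection numbers of special cycles in $\CN_{\bh}^\eps$}\label{section4}

\subsection{Traces on quiver Grassmannians}

Fix $V$ and $\theta$ as in a triple. We regard $\CR=\CR(V)$ and $\CR'=\CR'(V)$ as affine spaces over $\BF_q$. Their $k$-points are all the endomorphisms of $V_k=V\otimes_{\BF_{q^2}}k$ of degrees $1$ and $-1$.

For a vector $a$ with $\partial a=\theta$, put $b=v-a$ and $\Gr_a(V)=\prod_i\Gr(a_i,V_{k,i})$. Define
\[
\CM_a=\{(f,U)\in\CR\times\Gr_a(V)\mid fU_i\subset U_{i+1}\text{ for all }i\},\qquad\CM=\bigsqcup_{\partial a=\theta}\CM_a.
\]
Then $\CM_a$ is a vector bundle over $\Gr_a(V)$ of rank $r_a=\dim\CR-\sum a_ib_{i+1}$.

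Let $\CC^+\subset\CM\times_{\CR}\CM$ be the variety of $(f,U,U')$ such that $U\subset U'$ and $\CT=U'/U$ has dimension vector $\delta$. Let $\CC^-$ be its transpose. The variety $\CC^+$ is a vector bundle over a union of flag varieties. In $K$-theory we have
\begin{equation}\label{eqtangent}
\begin{aligned}
T_\CM&=\CR+\langle U,V/U\rangle,\\
T_{\CC^+}&=\CR+\langle U,\CT\rangle+\langle U,V/U'\rangle+\langle\CT,V/U'\rangle.
\end{aligned}
\end{equation}
The classes $\langle\cdot,\CT\rangle$ and $\langle\CT,\cdot\rangle$ have rank $0$. So $\CM$ and $\CC^\pm$ are smooth of the same pure dimension. They are proper over $\CR$.

Extend the form on $V$ to a $\sigma$-sesquilinear form $\{\ ,\ \}$ as in Section \ref{section2}. Put $\{f^\sharp x,y\}=\{x,fy\}$ and $U^\sharp_i=\{x\mid\{x,U_{1-i}\}=0\}$. The dimension vector of $U^\sharp$ is $a_i^\sharp=v_i-a_{1-i}$, and $\partial a^\sharp=\theta$ because $\omega$ is symmetric. The map $\Fr(f,U)=(f^\sharp,U^\sharp)$ is the Frobenius of an $\BF_q$-structure on $\CM\to\CR$. It interchanges $\CC^+$ and $\CC^-$.

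Fix $\ell\ne p$ and an isomorphism $\overline\BQ_\ell\cong\BC$. Let $K$ be the derived direct image of $\overline\BQ_\ell$ under $\CM\to\CR$. Pullback along the first projection of $\CC^\pm$, followed by the Gysin map of the second, defines endomorphisms $\eta_\pm$ of $K$ over $k$. For a word $\eps\in\{\pm\}^r$, put $\eta_\eps=\eta_{\eps_r}\cdots\eta_{\eps_1}$ and
\[
G(V,f,\theta)(\eps)=\Tr(\eta_\eps\circ\Fr^*\mid K_f).
\]
Traces on complexes are alternating sums. Frobenius conjugates $\eta_\eps$ into $\eta_{-\eps}$. So in this definition we may replace $\eta_\eps$ by $\frac12(\eta_\eps+\eta_{-\eps})$, which is defined over $\BF_q$.

\begin{proposition}\label{proptrace}
Let $F=\BF_q((\pi))$, and let $L$ be an integral chain of type $\tau$. Then
\[
\CI_{\bh}^\eps(L)=G(Q,u,\bh-\tau)(\eps).
\]
\end{proposition}

\begin{proof}
For $r=0$, both sides count the self-dual chains of type $\bh$ which contain $L$. Assume $r\ge1$.

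We use the trace formula of \cite[Proposition A.12]{YZ}. It concerns a proper map $\CM\to\CR$ over $\BF_q$ with $\CM$ smooth of pure dimension, and a cycle class of dimension $\dim\CM$ on a proper self-correspondence of $\CM$ over $\CR$. It says that the part above $f\in\CR(\BF_q)$ of the intersection of this class with the graph of Frobenius has degree equal to the trace on $K_f$ of the induced operator composed with Frobenius.

Apply this to the sum of the convolution $\CC^{\eps_1}*\dots*\CC^{\eps_r}$ and its Galois conjugate. The two terms contribute equally to each side. Hence $G(Q,u,\bh-\tau)(\eps)$ is the degree of the part above $u$ of the intersection, in $\CM^{2r}$, of $\prod_j\CC^{\eps_j}$ with
\[
\{(y_0,y_1;y_1,y_2;\dots;y_{r-1},y_r)\mid y_r=\Fr y_0\}\cong\CM^r.
\]

The intersection maps to the reduced finite scheme $\CR(\BF_q)$. Its fibre over $u$ classifies the sequences of $u$-stable subbundles $U^0,\dots,U^r$ of $Q$ with the prescribed inclusions and with $U^r=(U^0)^\sharp$. The condition $\partial a=\bh-\tau$ says that the preimages of the $U^j$ in $L_R^\vee$ have type $\bh$. So this fibre is the scheme $\CZ^\eps(L)$.

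The tangent bundle of $\CM^{2r}$ minus the two normal bundles is $\sum_{j=1}^r(T_{\CC^{\eps_j}}-y_j^*T_\CM)$. By \eqref{eqtangent}, this is the class $\Xi$. We conclude by Lemma \ref{lemFulton} and Proposition \ref{propXi}.
\end{proof}

\subsection{The Fourier transform of the traces}

Call a word \emph{odd alternating} if its length is odd and its consecutive signs are opposite. For a function $\varphi$ on words, put
\[
(\Delta\varphi)(\eps)=\sum_I\varphi(\eps|_{\{1,\dots,r\}\setminus I}),
\]
where $I$ runs over the subsets of $\{1,\dots,r\}$ for which $\eps|_I$ is odd alternating. This makes the space $\mathbb M$ of complex functions on words a $\BC[\Delta]$-module.

Let $\gamma_0$ be the characteristic function of the empty word, and put $\gamma_s=\Delta^s\gamma_0$. Explicitly, $\gamma_s(\eps)$ is the number of maps $\{1,\dots,r\}\to\{1,\dots,s\}$ such that $\eps$ is odd alternating on each of the $s$ fibres. We have
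\begin{equation}\label{eqgamma}
\sum_{r\ge0}\frac{z^r}{r!}\sum_{\eps\in\{\pm\}^r}\gamma_s(\eps)=(e^z-e^{-z})^s.
\end{equation}
In particular, the $\gamma_s$ are linearly independent.

\begin{proposition}\label{propG}
The function $G$, with values in $\mathbb M$, is admissible.
\end{proposition}

\begin{proof}
\emph{Property (a).} Let $\widehat K$ be the Fourier--Deligne transform of $K$ on $\CR'$, taken without shift. By the Grothendieck--Lefschetz formula,
\[
q^{\dim\CR}\,\widehat G(V,\xi,\theta)(\eps)=\Tr(\eta_\eps\circ\Fr^*\mid\widehat K_\xi).
\]
The annihilator of the subbundle $\CM_a\subset\CR\times\Gr_a(V)$ is
\[
\CM_a^\perp=\{(\xi,U)\mid\im\xi\subset U\subset\ker\xi\}.
\]
The Fourier transform takes the constant sheaf on a subbundle to a shifted and twisted constant sheaf on its annihilator \cite[Section 1.2]{Lau}. So $\widehat K$ is the sum of the direct images of $\overline\BQ_\ell(-r_a)[-2r_a]$ from the $\CM_a^\perp$. Hence $\widehat K_\xi=0$ if $\xi^2\ne0$, and otherwise
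\begin{equation}\label{eqstalk}
\widehat K_\xi=\bigoplus_aH^*(\Gr_{a-\rho}(H))(-r_a)[-2r_a].
\end{equation}

Since $\CM_a^\perp$ is a vector bundle over $\Gr_a(V)$, the cohomology of $\CR'_k$ with coefficients in $\widehat K$ maps isomorphically to $\widehat K_0$. Its map to $\widehat K_\xi$ is the sum of the restriction maps $H^*(\Gr_a(V))\to H^*(\Gr_{a-\rho}(H))$. These therefore commute with $\eta_\pm$. They are surjective, because the cohomology of a Grassmannian is generated by Chern classes. So it is enough to compute $\eta_\pm$ on $\widehat K_0=H_c^*(\CM)$.

Here $H_c^*(\CM_a)$ is identified with $H^*(\Gr_a(V))$ by the Gysin map of the zero section. Over the variety of flags $U\subset U'$, the bundle $\CC^+$ is a subbundle of the pullback of $\CM_a$, with quotient $\bigoplus_i\Hom(\CT_i,V_{i+1}/U'_{i+1})$. It is also a subbundle of the pullback of $\CM_{a+\delta}$, with quotient $\bigoplus_i\Hom(U_i,\CT_{i+1})$. By the excess intersection formula, $\eta_+$ (resp. $\eta_-$) is pullback to the flag variety, followed by multiplication by the Euler class of the first (resp. second) quotient, followed by pushforward.

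Both projections of the flag variety are products of projective bundles. For a bundle $N$, let $C_N(\zeta)=\prod(\zeta-x)$, where $x$ runs over its Chern roots. Put $\zeta_i=c_1(\CT_i)$, and let $\operatorname{Res}$ denote the coefficient of $\prod_i\zeta_i^{-1}$ in the expansion at infinity. For a polynomial $g$ in the Chern classes of the tautological bundles, the projective bundle formula gives
\begin{align*}
(\eta_+g)(U')&=\operatorname{Res}\ g(U'-\CT)\prod_i(-1)^{\rk(V_{i+1}/U'_{i+1})}\frac{C_{V_{i+1}/U'_{i+1}}(\zeta_i)}{C_{U'_i}(\zeta_i)},\\
(\eta_-g)(U)&=\operatorname{Res}\ g(U+\CT)\prod_i(-1)^{\rk(V_{i+1}/U_{i+1})-1}\frac{C_{U_i}(\zeta_{i+1})}{C_{V_{i+1}/U_{i+1}}(\zeta_{i+1})}.
\end{align*}
These formulas also hold when the source Grassmannian is empty and the target is not. In that case one denominator is $1$, so the residue is $0$.

On the Grassmannians of $H$, each of the bundles $U_i$ and $V_{i+1}/U_{i+1}$ differs from the corresponding bundle for $H$ by a trivial bundle of rank $\rho_i$. The same is true for $U'$. The resulting powers of $\zeta$ cancel in every fraction, and only the sign changes. Thus, under \eqref{eqstalk}, the operators $\eta_\pm$ on $\widehat K_\xi$ are $(-1)^{|\rho|}$ times the operators for $(H,\theta-\partial\rho)$ on the stalk at $0$.

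We have $\omega_i=a_i+b_{i+1}$, and hence
\[
\sum a_ib_{i+1}-\sum(a_i-\rho_i)(b_{i+1}-\rho_i)=\omega\cdot\rho-\rho\cdot\rho.
\]
Comparing the Tate twists, we get
\[
\widehat G(V,\xi,\theta)(\eps)=(-1)^{r|\rho|}q^{-\omega\cdot\rho+\rho\cdot\rho}\,\widehat G(H,0,\theta-\partial\rho)(\eps).
\]
Write $a^\sharp=a+j\delta$. The parity of $j$ does not depend on $a$. Both sides vanish unless $r\equiv j\pmod2$, since otherwise $\eta_\eps\circ\Fr^*$ preserves no summand of \eqref{eqstalk}. Now $\omega_i=a_i+a_{-i}+j$, and $\rho$ is symmetric. So $\omega\cdot\rho\equiv j|\rho|\pmod2$, which proves (a).

\emph{Property (b).} Let $\Omega\subset\CR(V)\times\CR(V^\circ)$ be the open set on which the second operator is invertible and the two operators have no common eigenvalue. It contains $(0,f^\circ)$. The conjugation map
\[
\prod_iGL(V_{k,i}\oplus V^\circ_{k,i})\times\Omega\to\CR(V\perp V^\circ)
\]
is smooth, because the commutator with a point of $\Omega$ is bijective on the off-diagonal blocks. By smooth base change, we can compute $\eta_\pm$ after restricting $\CM$ and $\CC^\pm$ to $\Omega$.

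Over $\Omega$, every stable subbundle is the direct sum of its two components, and the second component is $0$ or $V^\circ$. An inclusion with quotient of dimension vector $\delta$ therefore changes exactly one component. So the stalk of $K$ at $(0,f^\circ)$ is $K_0\otimes\BC^2$, where $K_0$ is the stalk for $V$, and the operators are $\eta_\pm\otimes1+1\otimes\eta^\circ_\pm$. On $\BC^2$ we have
\[
\eta_+^\circ=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad\eta_-^\circ=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\Fr^*=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The trace of $\eta^\circ_\eps\circ\Fr^*$ is $1$ if $\eps$ is odd alternating, and $0$ otherwise. Expanding $\eta_\eps$ gives (b).
\end{proof}

\subsection{The main theorem}

An integral chain is called \emph{minimal} if $\min_iv_i=0$. Its special cycles $\CZ^\eps(L)$ are empty for $r\ge1$.

\begin{lemma}\label{lemminimal}
For every type $\tau$, there is a minimal chain of type $\tau$ in some hermitian space of dimension $n$.
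\end{lemma}

\begin{proof}
Choose integers $l_i$, $i\in\BZ$, with $l_{i+1}-l_i=\tau_i$, and put $s=\max_i(l_i+l_{1-i})$. Take a basis $x_1,\dots,x_n$ and extend it by $x_{j-n}=\pi x_j$. Define $(x_j,x_{s+1-j})=\pi^{-1}$, and $(x_j,x_{j'})=0$ if $j+j'\not\equiv s+1\pmod n$. The lattices $\Lambda_j=\sum_{j'\le j}O_Ex_{j'}$ satisfy $\Lambda_j^*=\Lambda_{s-j}$. The chain $L_i=\Lambda_{l_i}$ has type $\tau$, and $v_i=s-l_i-l_{1-i}$.
\end{proof}

Let $N_{\bh}(L)$ be the number of self-dual chains of type $\bh$ which contain $L$. For $|\theta|=0$, put $e(\theta)=\sum_ia_{-i}\theta_i$, where $a$ is any vector with $\partial a=\theta$.

\begin{theorem}\label{thmmain}
Let $F$ be any nonarchimedean local field, and fix $m$, $n$ and $\bh$. For rational functions $c_{\bh}(\tau';T)\in\BQ(T)$ indexed by the types $\tau'$, and an integral chain $L$ of type $\tau$, put
\begin{equation}\label{eqW}
\CW_{\bh}(L,T)=q^{e(\bh-\tau)}\sum_wS_w(L)(-q)^{-\bh\cdot w}\,T^{2|w|-|v|}\,c_{\bh}(\tau+\partial w;T).
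\end{equation}
\begin{enumerate}
\item There is a unique choice of the $c_{\bh}(\tau';T)$ such that $\CW_{\bh}(L,T)=N_{\bh}(L)$ for every minimal chain $L$. It is determined by this equation for one minimal chain of each type.
\item With this choice, for every integral chain $L$ there are integers $\lambda_s$, almost all zero, such that
\[
\CW_{\bh}(L,T)=\sum_{s\ge0}\lambda_s(T^{-m}-T^m)^s.
\]
\item If $F=\BF_q((\pi))$, then $\CI_{\bh}^\eps(L)=\sum_s\lambda_s\gamma_s(\eps)$ for every word $\eps$. In particular, for every $r\ge0$,
\[
\sum_{\eps\in\{\pm\}^r}\CI^\eps_{\bh}(L)=\Bigl(-\frac Tm\frac d{dT}\Bigr)^r\CW_{\bh}(L,T)\Big|_{T=1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
If $\min v_i=0$, the correspondences $\CC^\pm$ are empty. Then $G(V,f,\theta)$ is $\gamma_0$ times the number of $\BF_q$-points of the fibre of $\CM$ over $f$. Apply Lemma \ref{lemunique} to the image of $G$ in $\mathbb M/\BC[\Delta]\gamma_0$. It shows that every value of $G$ is a finite sum $\sum\lambda_s\gamma_s$. We identify this value with $\sum\lambda_s\Delta^s\in\BC((T))$.

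For each $\theta$ with $|\theta|=0$ there is exactly one triple $(V,0,\theta)$ with $\min v_i=0$, since the symmetry of $\omega$ amounts to $(\partial v)_i=\theta_i-\theta_{-i}$. For this triple, the equation $J_\kappa=G$ reads
\[
\kappa(\theta)+\sum_{w\ne0}\kappa(\theta-\partial w)T^{2|w|}(-q)^{\theta\cdot w}q^{-w\cdot\partial w}\widetilde\Phi_w(V,0)=T^{|v|}G(V,0,\theta).
\]
These equations can be solved simultaneously for $\kappa(\theta)\in\BQ[[T]]$, by induction on the power of $T$. For this $\kappa$, Lemma \ref{lemunique} and Propositions \ref{propJ} and \ref{propG} give $G=J_\kappa$ on all triples.

Now let $L$ be an integral chain of type $\tau$, put $\theta=\bh-\tau$, and write $G(L)=G(Q',u,\theta)$. By \eqref{eqJnil}, Lemma \ref{lemshape} and Proposition \ref{propPhi},
\begin{multline*}
G(L)=e_0(X)\sum_{w,w'}S_w(L)\,\mu_{w'}(\tau+\partial w)\,\kappa(\theta-\partial w-\partial w')\\
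\times T^{2|w+w'|-|v|}(-q)^{(\bh-2\tau)\cdot(w+w')}q^{-(w+w')\cdot\partial(w+w')}.
\end{multline*}
The bilinear form $\sum_ia_{-i}(\partial a')_i$ is symmetric in $a$ and $a'$. Therefore
\[
w\cdot\partial w'=w'\cdot\partial w,\qquad e(\theta)-e(\theta-\partial w)=2\theta\cdot w-w\cdot\partial w.
\]
It follows that $G(L)$ is the right side of \eqref{eqW}, with
\begin{multline*}
c_{\bh}(\tau';T)=q^{-e(\bh-\tau')}e_0(X)\sum_{w'}\mu_{w'}(\tau')\,\kappa(\bh-\tau'-\partial w')\\
\times T^{2|w'|}(-q)^{(\bh-2\tau')\cdot w'}q^{-w'\cdot\partial w'}.
\end{multline*}
These series lie in $\BQ[[T]]$, and they depend neither on $L$ nor on $\tau$. With them we have
\begin{equation}\label{eqGW}
G(L)=\CW_{\bh}(L,T).
\end{equation}

If $L$ is minimal, then $\pi=u^m$ kills $Q$. So we can take $Q'=Q$ for any $F$, and $G(L)=N_{\bh}(L)$. Choose one minimal chain $L(\tau)$ of each type, by Lemma \ref{lemminimal}. The resulting linear system for the $c_{\bh}(\tau';T)$ has Laurent monomials on the right side, and its matrix has entries
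\[
\sum_{\tau+\partial w=\tau'}S_w(L(\tau))(-q)^{-\bh\cdot w}T^{2|w|}\in\BQ[T].
\]
This matrix is the identity at $T=0$. So the solution is unique and consists of rational functions. This proves (1).

For (2), it remains to prove integrality. The operator $\eta=\eta_++\eta_-$ commutes with Frobenius. By \eqref{eqgamma},
\[
\sum_s\lambda_s(e^z-e^{-z})^s=\Tr(e^{z\eta}\circ\Fr^*\mid K_u).
\]
The functions $z^ie^{jz}$ are linearly independent. So the coefficient of $e^{jz}$ on the left is the trace of Frobenius on the generalized eigenspace of $\eta$ for the eigenvalue $j$. This is an algebraic integer, since $K_u$ is the cohomology of a projective scheme over $\BF_q$. It is rational, since $G(L)\in\BQ((T))$. Hence $G(L)\in\BZ[T^{\pm m}]$, and descending induction on $s$ gives $\lambda_s\in\BZ$.

Finally, (3) follows from Proposition \ref{proptrace}, \eqref{eqGW} and \eqref{eqgamma}, on putting $T=e^{-z/m}$.
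\end{proof}

Without the factors $c_{\bh}$, the sum in \eqref{eqW} at $T=1$ is the density \eqref{eqalpha} of a self-dual chain of type $\bh$. The next proposition shows that the formula in (3) has the expected form. It is a constant times the $r$-th derivative of this uncorrected sum, plus terms which involve only lower derivatives of its partial sums over $\tau+\partial w=\tau'$.

\begin{proposition}\label{propregular}
The functions $c_{\bh}(\tau';T)$ are regular at $T=1$. For a fixed type $\tau$, the value $c_{\bh}(\tau+\partial w(Y);1)$ is positive and does not depend on $Y$.
\end{proposition}

\begin{proof}
Fix the module $L$ of type $\tau$, and let the nonsingular matrix $B$ vary among those which make $L$ integral. Let $\tau'$ run over the types $\tau+\partial w(Y)$; these include $\tau$. We claim that the functions
\[
B\mapsto\sum_{\tau+\partial w=\tau'}S_w(L)(-q)^{-\bh\cdot w}
\]
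are linearly independent.

The difference $\bh\cdot w(Y)-nw(Y)_0$ is bounded. The sum $\sum_Yq^{-2nw(Y)_0}$ converges, since up to a bounded factor it is the volume of the big cell in the compact Lagrangian Grassmannian of $U(n,n)$. So $Y\mapsto(-q)^{-\bh\cdot w(Y)}$ is square summable on $\Herm_n/\Lambda$. The dual group consists of the $B$ which make $L$ integral, and the singular ones have measure zero. The claim now follows from Plancherel's theorem.

We can therefore choose finitely many $B$ for which the equations \eqref{eqW} determine the $c_{\bh}(\tau';T)$ through a matrix which is invertible at $T=1$. Their left sides are Laurent polynomials, so the $c_{\bh}(\tau';T)$ are regular at $T=1$.

Let $M$ be a self-dual chain of type $\bh$. The nonempty fibres of $\phi\mapsto\phi^\dagger\phi$ over nonsingular forms are torsors under the unitary group of $M_E$, and the Haar measure induced on them does not depend on $B$. Counting $\Aut(M)$-orbits gives Siegel's formula $N_{\bh}(L)=C\alpha(M,L)$, where $C>0$ does not depend on $B$. In equal characteristic we also have $\CW_{\bh}(L,1)=N_{\bh}(L)$, by Theorem \ref{thmmain}(3) with $r=0$. By the claim and \eqref{eqalpha}, $q^{e(\bh-\tau)}c_{\bh}(\tau';1)=C$.

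To pass to a $p$-adic field, we check that the $c_{\bh}$ depend on $F$ only through $q$. By their explicit formula it suffices to check this for the $\mu_w(\tau')$. Use the count $n_w(P,0)$ in the proof of Lemma \ref{lemmu}. The pairings $Z$ are counted by surjections of $P'$ and $P$ onto a finite module and its dual. The forms $Y'|_{P''}$ are counted by surjections of $P''$ onto finite hermitian modules, and each has a number of extensions to $P'$ which depends only on $q$ and the lengths involved. As in Lemma \ref{lemshape}, all these numbers depend only on $q$ and on shapes.
\end{proof}

\section{The case of minuscule parahoric level}\label{section5}

Let $m=2$ and $\bh=(h,n-h)$, so that $X=T^4$. We write $y=-q$. Give the vectors $x_1,\dots,x_{n-t}$ the index $0$ and the vectors $y_1,\dots,y_t$ the index $1$. The chain $L$ which they generate has type $\tau=(t,n-t)$. If $L$ is not integral, all the densities and intersection numbers vanish. We therefore assume that $L$ is integral. Then $|v|=2(\val\det B+t)$ and $e(\bh-\tau)=-(h-t)^2$.

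The domain of $Z$ in the definition of $W_{t,i}(B,q^{-2s})$ is $\Hom(L,M)$, where $M$ is a self-dual chain of type $(i,n-i+2s)$. It has volume $q^{-2i(n-t)}$. In matrix terms, $\Lambda$ consists of the integral $Y$ whose lower right block of size $t$ is divisible by $\pi$. It has volume $q^{-t^2}$. Put $t'=t+w_1-w_0$, so that $\tau+\partial w=(t',n-t')$. By \eqref{eqalpha},
\begin{equation}\label{eqWti}
q^{2in}y^{-it}W_{t,i}(B,X)=q^{-t^2}\sum_wS_w(L)(y^{-n}X)^{w_1}y^{it'}.
\end{equation}

\begin{lemma}\label{lembase}
We have
\[
q^{2in}y^{-it}W_{t,i}(\bA_t,X)=q^{-t^2}\prod_{l=0}^{t-1}(y^i-y^l)\prod_{j=t+1}^n(1-y^{i-j}X).
\]
\end{lemma}

\begin{proof}
The $\Aut(L)$-orbit of $\bA_t$ consists of all $B$ for which $L$ is self-dual. These are the $B$ such that $B_{12}$ is integral and $B_{11}$ and $\pi B_{22}$ are unimodular. After averaging over this orbit, only the classes of the matrices $\diag(\pi^{-1}Y_1,Y_0)$ with $Y_0$ and $Y_1$ integral contribute to $S_w(L)$. For these, $w_j$ is the rank of $Y_j$ modulo $\pi$.

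The sum in \eqref{eqWti} now factors. We apply to each factor the identity
\[
\sum_Y\psi_0(\Tr Y)Z^{\rk Y}=\prod_{l=0}^{s-1}(1-y^lZ),
\]
where $Y$ runs over the hermitian matrices of size $s$ over $\BF_{q^2}$. It holds because, for $Z=y^{-N}$, both sides are $q^{s^2-2sN}$ times the number of orthonormal $s$-frames in $\BF_{q^2}^N$. Taking $(s,Z)=(t,y^{-i})$ and $(s,Z)=(n-t,y^{i-n}X)$ gives the lemma.
\end{proof}

\begin{proposition}\label{propexplicit}
We have $\CW_{\bh}(L,T)=X^{-d/2}\cD_{t,h}(B,X)$.
\end{proposition}

\begin{proof}
In the present notation, \eqref{eqW} says that
\[
\CW_{\bh}(L,T)=X^{-d/2}y^{ht}q^{-t^2}\sum_wS_w(L)(y^{-n}X)^{w_1}\,c'(t'),
\]
where $c'(t')=q^{-h^2}y^{ht'}X^{(h-t')/2}c_{\bh}((t',n-t');T)$. By the Vandermonde determinant, we can write $c'(t')=\sum_{i=0}^ng_iy^{it'}$ for $0\le t'\le n$, with $g_i\in\BQ(T)$ independent of $t$ and $B$. By \eqref{eqWti},
\[
\CW_{\bh}(L,T)=X^{-d/2}\sum_{i=0}^ng_i\,q^{2in}y^{(h-i)t}W_{t,i}(B,X).
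\]

For $B=\bA_t$ the chain $L$ is self-dual, and hence minimal. So the left side is $1$ if $t=h$, and $0$ otherwise. By Lemma \ref{lembase},
\[
\sum_{i=0}^ng_i\prod_{l=0}^{t-1}(y^i-y^l)\prod_{j=t+1}^n(1-y^{i-j}X)=\begin{cases}(-1)^h&\text{if }t=h,\\0&\text{if }t\ne h.\end{cases}
\]
This system is triangular with nonzero diagonal. We claim that its solution is $g_i=0$ for $i>h$, and
\[
g_i=\frac{(-1)^h(1-X)}{\prod_{0\le l\le h,\,l\ne i}(y^i-y^l)\prod_{j=h}^n(1-y^{i-j}X)}\qquad(0\le i\le h).
\]
For $t>h$ every term vanishes. For $t=h$ only the term $i=h$ remains, and it is $(-1)^h$. For $t<h$ the sum is $(-1)^h(1-X)$ times the divided difference, at the $h+1$ points $y^0,\dots,y^h$, of the polynomial
\[
\prod_{l=0}^{t-1}(\zeta-y^l)\prod_{j=t+1}^{h-1}(1-\zeta y^{-j}X).
\]
This polynomial has degree $h-1$ in $\zeta$, so the divided difference is $0$. This proves the claim, and we obtain \eqref{eqD}.
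\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Theorem \ref{thmB} follows from Proposition \ref{propexplicit} and Theorem \ref{thmmain}(3).

By Theorem \ref{thmmain}(2), the function $X^{-d/2}\cD_{t,h}(B,X)$ lies in $\BZ[X^{-1/2}-X^{1/2}]$. By \eqref{eqD}, $\cD_{t,h}(B,X)$ is a rational function of $X$ which is regular at $0$. So it lies in $\BZ[X]$. The invariance of $X^{-1/2}-X^{1/2}$ under $X^{1/2}\mapsto-X^{-1/2}$ gives $\cD_{t,h}(B,X)=(-X)^d\cD_{t,h}(B,X^{-1})$.

Now multiply the form on $\BV$ by $\pi$, and put $L'_i=L_{i+1}$. This chain is generated by $y_1,\dots,y_t$ with index $0$ and $\pi^{-1}x_1,\dots,\pi^{-1}x_{n-t}$ with index $1$. The Gram matrix of these vectors is $B^{\vee_t}$. The triple of $L'$ for the level $(n-h,h)$ is the triple of $L$ for the level $(h,n-h)$, with the grading shifted by one. Such a shift does not change $\CM$, $\CC^\pm$ or Frobenius. So the two triples have the same value of $G$.

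Since $\val\det B^{\vee_t}+n-h=d+2t-2h$, formula \eqref{eqGW} and Proposition \ref{propexplicit} give
\[
\cD_{t,h}(B,X)=X^{h-t}\cD_{n-t,n-h}(B^{\vee_t},X).\qedhere
\]
\end{proof}

\appendix
\section{Compatibility with Cho's constants}\label{appendix}

The setting of \cite{Cho} is $n=2N$ and $h=N$. Our $N$ and $t$ are called $n$ and $h$ there. We keep the notation $y=-q$. For $0\le i<N$, put
\[
\beta_i^t(X)=-\frac{y^{(N-i)(t-4N)}\prod_{l=0}^{N-1}(y^N-y^l)\prod_{j=1}^N(1-y^{-j}X)}{\prod_{0\le l\le N,\,l\ne i}(y^i-y^l)\prod_{j=N}^{2N}(1-y^{i-j}X)}.
\]
By \eqref{eqD} and Lemma \ref{lembase},
\begin{equation}\label{eqapp}
W_{N,N}(\bA_N,X)\,\cD_{t,N}(B,X)=W_{t,N}(B,X)-(1-X)\sum_{i<N}\beta_i^t(X)W_{t,i}(B,X).
\end{equation}
As in \cite{Cho}, a prime denotes $-d/dX$ at $X=1$. We omit the argument $X=1$, and we put $\beta_i^t=\beta_i^t(1)$.

\begin{proposition}
Over every $F$, we have
\begin{multline*}
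W'_{t,N}(B)-W'_{2N-t,N}(B^{\vee_t})=\sum_{i<N}\beta_i^tW_{t,i}(B)\\
-\sum_{i<N}\beta_i^{2N-t}W_{2N-t,i}(B^{\vee_t})+(t-N)W_{t,N}(B).
\end{multline*}
If $F=\BF_q((\pi))$ and $\val\det B+N$ is odd, then
\[
\CI^+_{t,N}(B)=\CI^-_{t,N}(B)=\frac1{W_{N,N}(\bA_N)}\Bigl(W'_{t,N}(B)-\sum_{i<N}\beta_i^tW_{t,i}(B)\Bigr).
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thmA}, the right side of \eqref{eqapp} equals $X^{N-t}$ times the same expression for $(2N-t,B^{\vee_t})$. The value at $X=1$ gives $W_{t,N}(B)=W_{2N-t,N}(B^{\vee_t})$. The derivative at $X=1$ then gives the first formula.

If $d$ is odd, the functional equation gives $\cD_{t,N}(B,1)=0$. By Theorem \ref{thmmain}(3), both intersection numbers are $\lambda_1=\cD_{t,N}'(B)$. Differentiating \eqref{eqapp} gives the second formula.
\end{proof}

By the uniqueness in \cite[Theorem 3.16]{Cho}, the $\beta_i^t$ are Cho's constants, and the remaining constant of that theorem is $t-N$. For example, for $N=1$ we find $\beta_0^0=q^{-2}(q^2-1)^{-1}$ and $\beta_0^1=-q^{-1}(q^2-1)^{-1}$. For general $N$ we find
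\[
\beta_{N-1}^{N-1}=\frac{1-y^N}{y^{3N+1}(1-y)(1-y^{-N-1})}.
\]
These agree with the values computed in \cite[Section 4 and Proposition A.1]{Cho}.

\end{document}
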